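\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tow}{Tow}
\DeclareMathOperator{\SL}{SL}

\title{An Effective Einsiedler--Katok--Lindenstrauss Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

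\begin{document}
\maketitle

\begin{abstract}
Littlewood's conjecture says that $\liminf q\|q\alpha\|\|q\beta\|=0$ for all real $\alpha,\beta$. Einsiedler, Katok and Lindenstrauss proved that the exceptions have Hausdorff dimension zero. Their proof passes to a limit measure and gives no rate.

We prove an effective version. The pairs with $\liminf q\log^{(k)}(q)\|q\alpha\|\|q\beta\|>0$ form a set of packing dimension at most $C(0.999)^k$, where $\log^{(k)}$ is the $k$-fold iterated logarithm and $C$ is absolute. In particular $\liminf q\log^*(q)\|q\alpha\|\|q\beta\|=0$ outside a set of dimension zero.

The proof is finitary and uses no measure classification. Its tools are a counting argument that separates the points of a long orbit segment, an entropy pigeonhole argument that makes the root coordinates of these points almost independent, and an inequality for sums with a porous set.
\end{abstract}

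\tableofcontents

\section{Introduction}

Many questions in Diophantine approximation ask whether an orbit of the diagonal group in a space of lattices is bounded. A single orbit is hard to follow, so one averages it, passes to a limit and classifies the resulting invariant measure. The best known test of this method is Littlewood's conjecture, which predicts that
\begin{equation}\label{eq:LC}
\liminf_{q\to\infty}q\,\|q\alpha\|\,\|q\beta\|=0
\end{equation}
for all real $\alpha,\beta$. Here $\|\cdot\|$ is the distance to the nearest integer.

\begin{theorem}[Einsiedler--Katok--Lindenstrauss \cite{EKL}]\label{thm:EKL}
The set of $(\alpha,\beta)\in\R^2$ for which \eqref{eq:LC} fails has Hausdorff dimension zero.
\end{theorem}

One expects \eqref{eq:LC} to hold with room to spare. For a function $f$ tending to infinity, put
\[
E(f)=\Bigl\{(\alpha,\beta)\in\R^2:\ \liminf_{q\to\infty}q\,f(q)\,\|q\alpha\|\,\|q\beta\|>0\Bigr\}.
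\]
For which $f$ is $E(f)$ still small? The proof of Theorem~\ref{thm:EKL} does not say. It builds a measure of positive entropy as a limit of averages, and the length of the averages has disappeared by the time the measure is classified. Compactness recovers some $f\to\infty$ with $\dim E(f)=0$, but no lower bound on its growth. To make Theorem~\ref{thm:EKL} effective is to name such an $f$, and to our knowledge this has not been done.

Gekhtman, Machado, Solan and Yifrach \cite{GMSY} recently overcame the same kind of difficulty for the Nevo--Zimmer theorem. They keep the finite average, which is almost invariant. In place of an ergodic theorem they use their \emph{entropigeonhole principle}: if two averages disagree at some scale, a bounded entropy moves by a definite amount, so there are scales at which they agree. We carry this idea over to the diagonal action.

Logarithms are in base $2$. We write $\log^{(k)}$ for the $k$-fold iterate, and $\log^*q$ for the least $k$ with $\log^{(k)}q\le1$.

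\begin{theorem}[Littlewood's conjecture with a rate]\label{thm:A}
There is an absolute constant $C$ such that, for every $k\ge1$, the set $E(\log^{(k)})$ has packing dimension, and hence Hausdorff dimension, at most $C(0.999)^k$. In particular,
\[
\liminf_{q\to\infty}q\,\log^*(q)\,\|q\alpha\|\,\|q\beta\|=0
\]
for all $(\alpha,\beta)$ outside a set of packing dimension zero.
\end{theorem}

\subsection{Context}

Rates in \eqref{eq:LC} are known for pairs of special kinds. Gallagher \cite{Ga} showed that $E(\log^2)$ is Lebesgue null. Cassels and Swinnerton-Dyer \cite{CSD} proved \eqref{eq:LC} for pairs in a common cubic field, and Peck \cite{Pe} gained a logarithm for those pairs. Pollington and Velani \cite{PV} gained a logarithm for a set of badly approximable pairs of full dimension. None of these results bounds the dimension of $E(f)$. Usuki \cite{Us} counts the solutions of $q\|q\alpha\|\|q\beta\|<\eps$ outside a set of small dimension, for fixed $\eps$, using the measure classification of \cite{EKL}.

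In the other direction, Badziahin \cite{Ba} proved that $E(\log\cdot\log\log)$ has dimension $2$. Badziahin and Velani \cite{BV} conjecture that $E(\log^\lambda)$ is empty for $\lambda<1$.

The closest effective result is that of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}, who made the theorems of Rudolph--Johnson and Furstenberg on $\times a,\times b$ quantitative. Their argument uses the group structure of the circle. For $\SL_3$, Theorem~\ref{thm:EKL} rests on the high entropy method of Einsiedler and Katok \cite{EK} and the low entropy method of Lindenstrauss \cite{Li}. We do not quantify these two separately. One argument covers both cases, and it needs only Minkowski's theorems and elementary properties of Shannon entropy.

\begin{remark}[On the rate]
Our rate is far from the conjectured one. Each reduction of the dimension by a constant factor costs a further logarithm, and we do not obtain dimension zero for any fixed $k$. The loss has a single source, described in Section~\ref{sss:assembling}. All constants are effectively computable.
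\end{remark}

\subsection{Almost bounded orbits and their leaves}

Let $G=\SL_3(\R)$ and let $X=G/\SL_3(\Z)$ be the space of unimodular lattices in $\R^3$. For a vector or a matrix, $|\cdot|$ is the largest absolute value of an entry. Put
\begin{gather*}
K_\eps=\{x\in X:|v|\ge\eps\text{ for all nonzero }v\in x\},\\
A_R=\{\diag(2^{t_1},2^{t_2},2^{t_3}):t_1+t_2+t_3=0,\ |t_i|\le R\}.
\end{gather*}
A \emph{root} $r$ is an ordered pair of distinct indices in $\{1,2,3\}$. We write $E_r$ for the corresponding elementary matrix and $u_r(s)=I+sE_r$.

\begin{definition}
The set of \emph{almost bounded} points and its \emph{leaves} are
\[
\Omega(\eps,R)=\{x\in X:A_Rx\subset K_\eps\},\qquad
S_r(x;\eps,R)=\{s\in[0,1):u_r(s)x\in\Omega(\eps,R)\}.
\]
For an integer $M\ge1$, let $\cN(\eps,M)$ be the least positive integer such that every leaf $S_r(x;\eps,M)$ meets at most $\cN(\eps,M)$ dyadic intervals of length $2^{-M}$. Put
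\[
D(\eps,M)=\tfrac1M\log\cN(\eps,M)\in[0,1].
\]
\end{definition}

\subsection{The main theorem}

Let $\Tow_0(y)=y$ and $\Tow_{k+1}(y)=2^{\Tow_k(y)}$. Theorem~\ref{thm:A} follows from this finite statement.

\begin{theorem}[Entropy of leaves]\label{thm:B}
There is an absolute constant $C$ such that, for $0<\eps\le1/2$, $k\ge1$ and $M\ge\Tow_k(1/\eps)$,
\[
D(\eps,M)\le C(0.999)^k.
\]
\end{theorem}

\subsection{Methods: finite averages in place of invariant measures}

Write $u=u_{13}$, $a=\diag(2^{1/2},1,2^{-1/2})$ and $b=\diag(2,2^{-2},2)$. Then $au(s)a^{-1}=u(2s)$, while $b$ commutes with $u$. Suppose that a leaf $S$ is large. For $s\in S$ and a time $n$ we study the \emph{cloud}
\[
\{a^nb^tu(s)x:0\le t<N\}.
\]
Changing $s$ moves every point of the cloud by the same element of $u(\R)$. This use of a commuting direction goes back to Host \cite{Hos} and is central in \cite{EK,Li,EKL}.

\subsubsection{Separation by counting}

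If two points of the cloud stay close during a time interval, then the binary digits of $s$ in the first half of the interval are essentially determined. This cannot happen often when $S$ is nearly as large as a leaf can be. So the cloud has positive entropy at scale $\log N$, even when $b$ has zero entropy. The counting plays the part that Margulis functions play for random walks \cite{BQ,BH}.

\subsubsection{The entropigeonhole principle for roots}

Inside a small ball, compare the entropy of one root coordinate of the cloud with its entropy given all the other coordinates. Almost invariance under $a$ and $b$ shows that any gap between the two is lost when we pass to a smaller ball. The gaps telescope, so at some radius the coordinates are almost independent. This is where we use the idea of \cite[Section 6]{GMSY}, which is also related to Tao's entropy decrement argument \cite{Ta}. The conclusion is a finite form of the product structure in \cite{BPS,EK}.

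\subsubsection{Sums with a porous set}

Changing $s$ adds a multiple of one root coordinate to another, and leaves the average entropy unchanged. But leaves are porous, and adding an almost independent variable of positive entropy to a variable with porous support increases entropy. This principle is Hochman's \cite{Hoc}; we give a short direct proof with explicit constants. The general plan of first finding positive dimension and then increasing it by a shear appears in \cite{LM,BH}.

\subsubsection{Assembling}\label{sss:assembling}

The three steps contradict one another unless $D$ drops by a constant factor between a scale $m$ and an exponentially larger scale $M$. The exponential appears because a cloud of entropy $\log N$ may need a time of order $N$ to separate. Iterating the drop gives Theorem~\ref{thm:B}.

\subsection{Applications and outlook}

Theorem~\ref{thm:B} also gives an effective form, in three variables, of the result of \cite{EKL} on products of linear forms. The exponent $2$ below is the dimension of the diagonal group. Balls are taken in the metric induced by a right-invariant Riemannian metric on $G$.

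\begin{corollary}\label{cor:C}
There is an absolute constant $C$ such that, for $0<\eps\le1/2$, $k\ge1$ and $n\ge\Tow_k(1/\eps)$, the set $\Omega(\eps,n)$ can be covered by $2^{(2+C(0.999)^k)n}$ balls of radius $2^{-n}$.
\end{corollary}

We do not treat $\SL_d$ for $d\ge4$ or the $p$-adic Littlewood conjecture. The main question left open is whether $E(\log^{(k)})$ has dimension zero for some fixed $k$.

\subsection{Organisation of the paper}

Sections~\ref{sec:symbols} and~\ref{sec:notation} fix notation and prove two lemmas on leaves. Section~\ref{sec:porous} treats porosity. Section~\ref{sec:cloud} states the drop in $D$ and separates the cloud. Section~\ref{sec:pigeon} contains the entropigeonhole argument, and Section~\ref{sec:drop} completes the proof of the drop. The results above are deduced in Section~\ref{sec:iteration}.

\section{Symbols used in the paper}\label{sec:symbols}

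\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{ll}
\hline
Symbol & Meaning\\
\hline
$\fg$, $w_r$ & Real $3\times3$ matrices of trace zero; the $r$-entry of $w$.\\
$\delta$ & A lower bound for the injectivity radius.\\
$m$, $M$ & The lower and upper scales in Proposition~\ref{prop:drop}.\\
$N$, $T$ & The size of the cloud and the time it takes to separate.\\
$z$, $\sigma$ & A random point of the cloud and a random shear.\\
$2^{-p}$, $j$ & The radius of a small ball; the number of further digits observed.\\
$\varphi_r$, $\psi_r$ & The entropy of a root coordinate, alone and given the others.\\
\hline
\end{tabular}
\end{center}

The letters $C,c$ and all implied constants are absolute. Throughout, $0<\eps\le1/2$.

\section{Definitions and notation}\label{sec:notation}

\subsection*{Entropy}

We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. Besides the chain rule and Pinsker's inequality we use two standard facts. First, if a variable $Y$ takes at most $n_1$ values on an event of probability $\pi$, and at most $n_2$ values in all, then
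\begin{equation}\label{eq:fano}
H(Y)\le1+\log n_1+(1-\pi)\log n_2.
\end{equation}
Second, two laws on a set of $n$ elements at total variation distance $\tau$ have entropies differing by at most $1+\tau\log n$.

\subsection*{Matrices and lattices}

Conjugation by $a$ multiplies the entries $12$, $23$, $13$ of a matrix by $\sqrt2,\sqrt2,2$, and divides the entries $21$, $32$, $31$ by the same numbers. If $h'=u(\omega)hu(-\omega)$, then $h$ and $h'$ agree below the diagonal, and
\begin{equation}\label{eq:shear}
h'_{12}=h_{12}+\omega h_{32},\qquad
h'_{23}=h_{23}-\omega h_{21},\qquad
h'_{13}=h_{13}+\omega(h_{33}-h_{11})-\omega^2h_{31}.
\end{equation}
For a root $r=(i,i')$, let $g_r(\lambda)$ be the diagonal matrix with $2^\lambda$ in position $i$, $2^{-\lambda}$ in position $i'$ and $1$ in the remaining position. For $\lambda\ge0$, conjugation by $g_r(\lambda)$ multiplies the $r$-entry by $4^\lambda$, and every other entry by a factor in $[4^{-\lambda},2^\lambda]$.

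By Minkowski's second theorem, a lattice in $K_\eps$ has a basis of vectors of norm $O(\eps^{-2})$. Hence we can fix $\delta=c\eps^3$, with $c$ small, so that
\begin{equation}\label{eq:inj}
h\mapsto hy\text{ is injective on }\{h\in G:|h-I|\le4\delta\}\text{ for every }y\in K_{\eps/2}.
\end{equation}
Indeed, if $h_1y=h_2y$, then $h_1^{-1}h_2$ preserves $y$ and moves each basis vector by less than $\eps/2$.

\subsection*{Leaves}

Signed permutation matrices in $G$ preserve $\Omega(\eps,R)$ and permute the matrices $E_r$ transitively. So a statement about all leaves need only be proved for $r=13$. A dyadic interval of length $2^{-n}$ is said to have \emph{generation} $n$.

\begin{lemma}[Restriction]\label{lem:restrict}
Let $J$ be a dyadic interval of generation $n$, and suppose $n+l\le2(R-m)$. Then $S_r(x;\eps,R)\cap J$ meets at most $2^{D(\eps,m)l+m}$ intervals of generation $n+l$.
\end{lemma}

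\begin{proof}
Take $r=13$, and let $s_J$ be the left endpoint of $J$. If $s=s_J+2^{-n}\omega$ lies in the leaf, then
\[
u(\omega)a^nu(s_J)x=a^nu(s)x\in\Omega(\eps,R-n/2)\subset\Omega(\eps,m).
\]
So the next $m$ digits of $s$ take at most $\cN(\eps,m)$ values. Apply this $\lfloor l/m\rfloor$ times. Fewer than $m$ digits remain.
\end{proof}

The next lemma says that, in a small ball, each root coordinate of an almost bounded point lies on a single leaf.

\begin{lemma}[Thickened leaves]\label{lem:thick}
Let $j$ be larger than an absolute constant, and let $p\ge5j$. Fix a root $r$, a point $y\in X$, and $w_0\in\fg$ with $|w_0|\le2^{-p/2}$. There is $y_r\in X$ with the following property. If $v\in\fg$, $|v|\le2$, $v_r\in[0,1)$ and
\[
z=\exp(w_0+2^{-p}v)y\in\Omega(\eps,p),
\]
then $v_r\in S_r(y_r;\eps/2,j)$.
\end{lemma}

\begin{proof}
Put $g=g_r(p/2)$ and $y_r=g\exp(w_0)y$. We have $z=\exp\bigl(2^{-p}v+O(2^{-3p/2})\bigr)\exp(w_0)y$. Hence
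\[
gz=\exp\bigl(v_rE_r+O(2^{-p/2})\bigr)y_r,
\]
so $u_r(v_r)y_r=hgz$ with $h=I+O(2^{-p/2})$. Now $gz\in\Omega(\eps,j)$. For $g'\in A_j$ we have $g'hg'^{-1}=I+O(2^{2j-p/2})=I+O(2^{-j/2})$, and this matrix maps $K_\eps$ into $K_{\eps/2}$.
\end{proof}

\section{Porosity and sums}\label{sec:porous}

\begin{definition}
A set $F\subset\R$ is \emph{$(\rho,j)$-porous} if every interval of length $\lambda\in[2^{-j},1]$ contains an open interval of length $\rho\lambda$ disjoint from $F$.
\end{definition}

\begin{lemma}[Leaves are porous]\label{lem:porous}
If $j\ge C\log(1/\eps)$, then every leaf $S_r(x;\eps,j)$ is $(c\eps^{15},j)$-porous.
\end{lemma}

\begin{proof}
Take $r=13$ and an interval $J$ of length $\lambda\in[2^{-j},1]$. We may assume that the middle third of $J$ contains a point $s_0$ of the leaf. Define the real number $i$ by $2^i\lambda=C_1\eps^{-6}$, with $C_1$ a large constant, and put $y=a^iu(s_0)x$. Since $i/2\le j/2+O(\log(1/\eps))\le j$, we have $y\in K_\eps$.

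Take a basis of $y$ with norms at most $C_2\eps^{-2}$. Its determinant is $\pm1$, so one of its vectors $v$ has $|v_3|\gg\eps^4$. For $C_1$ large, $\omega_0=-v_1/v_3$ satisfies $|\omega_0|\le C_1\eps^{-6}/4$.

Let $|\omega-\omega_0|<c_1\eps^9$. Then $s=s_0+2^{-i}\omega$ lies in $J$, and the lattice $a^iu(s)x=u(\omega)y$ contains the vector $(O(c_1\eps^7),v_2,v_3)$. Put $\mu=2C_2\eps^{-3}$ and $g=\diag(\mu^2,\mu^{-1},\mu^{-1})$. For $c_1$ small, $g$ maps this vector to one of norm less than $\eps$. As $ga^i\in A_j$, the point $s$ is not in the leaf. These points $s$ fill an interval of length $\gg\eps^{15}\lambda$.
\end{proof}

\begin{lemma}[Sums with a porous set]\label{lem:sum}
Let $F$ be $(\rho,j)$-porous, with $\rho\le1/2$. Let $Y,W$ be random variables with finitely many values in $2^{-j}\Z$, such that $\operatorname{dist}(Y,F)\le2^{-j}$ and $|W|\le5$. Then for every integer $L\ge1$,
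\[
H(W)\le\frac{3j}{L}+O\Bigl(L4^L\rho^{-2}\bigl(I(W;Y)+I(W;Y+W)\bigr)+L+\log(1/\rho)\Bigr).
\]
\end{lemma}

\begin{proof}
Write $W_i=2^{-i}\lfloor2^iW\rfloor$ and $i_0=\lceil\log(8/\rho)\rceil$. Fix $i$ with $i_0\le i\le j-L$, and put $\lambda=8\cdot2^{-i}/\rho\in[2^{-j},1]$. By porosity, each interval $[n\lambda,(n+1)\lambda]$, $n\in\Z$, contains a point $c_n$ at distance at least $4\cdot2^{-i}$ from $F$. Define the sawtooth function
\[
\Phi(y)=y-\max\{c_n:c_n\le y\}\in[0,2\lambda].
\]
The variable $Y$ stays at distance at least $3\cdot2^{-i}$ from every $c_n$, and $0\le W-W_i<2^{-i}$. Therefore
\[
W-W_i=\Phi(Y+W-W_i)-\Phi(Y).
\]
Given $W_i$, the two terms on the right are functions of $Y+W$ and of $Y$, with values in $[0,2\lambda]$. Pinsker's inequality, applied to each of them, gives
\[
\E\bigl|\E[W\mid W_{i+L}]-\E[W\mid W_i]\bigr|^2\ll\lambda^2\iota_i,
\]
where $\iota_i=I(W_{i+L};Y\mid W_i)+I(W_{i+L};Y+W\mid W_i)$.

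By Chebyshev's inequality, the two conditional expectations differ by at most $2^{-i-L}$ outside an event of probability $O(4^L\rho^{-2}\iota_i)$. The first of them lies in $[W_{i+L},W_{i+L}+2^{-i-L})$. So, outside that event, $W_{i+L}$ takes at most three values once $W_i$ is known. By \eqref{eq:fano},
\[
H(W_{i+L}\mid W_i)\le3+O(L4^L\rho^{-2}\iota_i).
\]
Sum over $i=i_0,i_0+L,\dots$. By the chain rule, $\sum\iota_i\le I(W;Y)+I(W;Y+W)$. The digits of $W$ not covered by these blocks contribute $O(i_0+L)$.
\end{proof}

\section{The cloud and its separation}\label{sec:cloud}

\subsection{Statement of the drop}

\begin{proposition}[Drop in entropy]\label{prop:drop}
Put $\eta=1/200$. There is an absolute constant $C_0$ with the following property. If $0<d\le1$, and $m,M$ are integers with $m\ge(2^{1/d}/\eps)^{C_0}$ and $M\ge2^{m^4}$, then
\[
D(\eps,M)\le\max\{d,\ (1-\eta)D(\eps/2,m)\}.
\]
\end{proposition}

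The proof is by contradiction and runs until the end of Section~\ref{sec:drop}.

\medskip\noindent\textbf{Standing assumptions.} Put $D=D(\eps/2,m)$, and assume $D(\eps,M)>\max\{d,(1-\eta)D\}$. We write $o(1)$ for a quantity that is as small as we wish when $C_0$ is large. We have $D(\eps,m)\le D$, so Lemma~\ref{lem:restrict} gives $D(\eps,M)\le D+m/M$. Hence $D\ge d/2\ge1/\log m$. Set
\[
\ell=\lceil m^{3/2}\rceil,\qquad j=2m^2,\qquad p_0=8m^3,\qquad T=2m^4,\qquad N=\lfloor2^{DT/8}\rfloor.
\]
Then $2^{m^3}\le N\le M^{1/4}$.

Choose $x\in X$ and $S\subset S_{13}(x;\eps,M)$ such that the points of $S$ lie in distinct intervals of generation $M$ and
\begin{equation}\label{eq:large}
\#S\ge2^{(1-\eta)DM}.
\end{equation}
By Lemma~\ref{lem:restrict}, for $n,l\le M$ with $n+l\le3M/2$,
\begin{equation}\label{eq:cont}
\text{given the first $n$ digits of $s\in S$, the next $l$ digits take at most $2^{Dl+m}$ values.}
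\end{equation}

Let $s\in S$, $n\in\{0,\dots,M-1\}$ and $t\in\{0,\dots,N-1\}$ be uniform and independent, and put
\[
z=a^nb^tu(s)x\in\Omega(\eps,M/4).
\]
The cloud is the law of $z$ given $(s,n)$. Let $s'$ be a conditionally independent copy of $s$ given $n$ and the first $n$ digits of $s$, with $t$ independent of $(s,s',n)$. Then $(s',n,t)$ has the same law as $(s,n,t)$, and
\begin{equation}\label{eq:zprime}
z':=a^nb^tu(s')x=u(\sigma)z,\qquad\sigma:=2^n(s'-s)\in(-1,1).
\end{equation}

\subsection{The shear is rarely small}

\begin{lemma}\label{lem:sigma}
$\Prob(|\sigma|<2^{-\ell})\le2\eta$.
\end{lemma}

\begin{proof}
Condition on $n$ and the first $n$ digits of $s$. Let $\pi$ be the largest conditional probability that $s$ lies in three given consecutive intervals of generation $n+\ell$. The conditional probability that $|\sigma|<2^{-\ell}$ is at most $\pi$.

By \eqref{eq:fano} and \eqref{eq:cont}, the conditional entropy of the next $\ell$ digits is at most $3+m+(1-\pi)D\ell$. By the chain rule and \eqref{eq:large}, its average is at least $(1-\eta)D\ell-\ell^2/M$. Hence $\E\pi\le\eta+(m+4)/(D\ell)=\eta+o(1)$.
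\end{proof}

\subsection{Encounters}

Fix $s\in S$ and $0\le t<t'<N$. Put $\tau=t'-t$ and $z_i=a^ib^tu(s)x$. The pair $(t,t')$ is \emph{close at time $i$} if $b^\tau z_i=g_iz_i$ for some $g_i\in G$ with $|g_i-I|\le\delta$. By \eqref{eq:inj}, $g_i$ is unique, and $g_{i+1}=ag_ia^{-1}$ if the pair is close at both times.

\begin{definition}
An \emph{encounter} of $s$ is a pair $(t,t')$ together with a maximal interval of integers $[n_0,n_0+\Delta]\subset[0,M]$ on which it is close, provided that $\Delta\ge T$.
\end{definition}

\begin{lemma}[An encounter determines digits]\label{lem:encounter}
Fix $t,t',n_0,\Delta$ and a string of $n_0$ digits. Consider the $s\in S$ that begin with this string and have this encounter. Their next $\lfloor\Delta/2\rfloor$ digits take $O(1)$ values if $n_0>0$, and $2^{O(N)}$ values if $n_0=0$.
\end{lemma}

\begin{proof}
Write $s=s_0+2^{-n_0}\omega$, where $s_0$ is given by the string and $\omega\in[0,1)$. Then $z_{n_0}=u(\omega)y$, where $y=a^{n_0}b^tu(s_0)x\in K_{\eps/2}$ does not depend on $\omega$. The matrix $h=u(-\omega)g_{n_0}u(\omega)$ satisfies $hy=b^\tau y$ and $|h-I|\le4\delta$. By \eqref{eq:inj}, $h$ does not depend on $\omega$ either.

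The pair is still close at time $n_0+\Delta$, so \eqref{eq:shear} gives
\begin{gather*}
|h_{12}+\omega h_{32}|\le\delta2^{-\Delta/2},\qquad
|h_{23}-\omega h_{21}|\le\delta2^{-\Delta/2},\\
|h_{13}+\omega(h_{33}-h_{11})-\omega^2h_{31}|\le\delta2^{-\Delta}.
\end{gather*}
Put $\kappa=\max\{|h_{21}|,|h_{32}|,|h_{31}|,|h_{33}-h_{11}|\}$. If $\kappa>0$, one of these inequalities confines $\omega$ to at most two intervals of length $O\bigl((1+\delta/\kappa)2^{-\Delta/2}\bigr)$. It remains to bound $\kappa$ from below.

Suppose $n_0>0$. The pair is not close at time $n_0-1$, so $|a^{-1}g_{n_0}a-I|>\delta$. Conjugation by $a^{-1}$ enlarges only the entries below the diagonal, and at most doubles them. These entries are the same for $g_{n_0}$ and $h$. Hence $\kappa\ge\delta/2$.

For $n_0=0$ we make quantitative the repeated eigenvalue argument by which \cite{EKL} exclude exceptional returns. The matrix $\gamma=b^{-\tau}h$ preserves the lattice $y$, so its characteristic polynomial has integer coefficients. Now $h$ is within $\kappa$ of an upper triangular matrix $h_0$ whose entries $11$ and $33$ are equal, and $b^{-\tau}h_0$ has a repeated eigenvalue. The discriminant of the characteristic polynomial has degree $6$ in the entries, which are $O(4^N)$. So the discriminant for $\gamma$ is $O(4^{6N}\kappa)$.

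If it were zero, the eigenvalues of $\gamma$ would be integers with product $1$, and so $\operatorname{tr}\gamma\le3$. But $\operatorname{tr}\gamma\ge4^\tau h_{22}>3$. The discriminant is therefore a nonzero integer, and $\kappa\gg4^{-6N}$.
\end{proof}

\begin{lemma}[Separation]\label{lem:separation}
With probability at least $1-26\eta$ over $(s,n)$, we have $n\ge T$ and no pair $(t,t')$ is close throughout $[n-T,n]$.
\end{lemma}

\begin{proof}
Call a time \emph{bad} for $s$ if it lies in the interval of some encounter of $s$. Since $T/M\le\eta$, it suffices to show that at most $\eta\,\#S$ points of $S$ have more than $24\eta M$ bad times.

Let $s$ be such a point. From a finite family of intervals one can select disjoint ones that cover at least half of the union. So $s$ has a family of encounters with disjoint intervals of total length $\Lambda\ge8\eta M$. There are at most $\Lambda/T\le M/T$ of them. We count the possibilities.
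\begin{itemize}
\item The endpoints of the intervals can be chosen in $2^{O((M/T)\log T)}$ ways.
\item Given the intervals, the pairs $(t,t')$ can be chosen in at most $N^{2\Lambda/T}\le2^{D\Lambda/4}$ ways.
\item Given these data, choose the digits of $s$ from left to right. By Lemma~\ref{lem:encounter}, the first halves of the intervals allow $2^{O(M/T+N)}$ choices in all, since at most one interval starts at $0$. The other digits form at most $M/T+1$ blocks, and by \eqref{eq:cont} they allow $2^{D(M-\Lambda/2)+O(mM/T)}$ choices.
\end{itemize}
All the error terms in the exponents are $o(1)DM$, and $D\Lambda/4\ge2\eta DM$. So there are at most $2^{(1-2\eta+o(1))DM}$ such points $s$. By \eqref{eq:large}, this is at most $\eta\,\#S$.
\end{proof}

\section{Product structure via the entropigeonhole principle}\label{sec:pigeon}

\subsection{Preparation and notation}

Call a symmetric convex set $B\subset\fg$ \emph{admissible} if
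\[
\{|w|\le2^{-1.8p_0}\}\subset B\subset\{|w|\le C2^{-p_0}\}.
\]
On bounded multiples of such a set, $\exp$ is additive up to an error $O(2^{-2p_0})$, which is negligible compared with $B$. A partition of a subset of $X$ is \emph{$B$-adapted} if each atom lies in a set $\exp(CB)y$, and each set $\exp(B)y$ meets at most $C$ atoms. We use two properties.
\begin{enumerate}
\item[(P1)] If $\cP$ is $B$-adapted and $g\in G$, then $g\cP$ is $\Ad(g)B$-adapted.
\item[(P2)] Let $B,B'$ be admissible with $B\subset CB'$, and let $\cP,\cP'$ be adapted to $B,B'$ respectively. Then each atom of $\cP$ meets $O(1)$ atoms of $\cP'$. So $H(\cP'\mid\cP)=O(1)$ for any measure carried by both domains.
\end{enumerate}
The first is immediate. The second holds because $\exp(CB)$ is covered by $O(1)$ right translates of $\exp(B')$.

Choose a maximal $2^{-p_0}$-separated set of centres in $K_\eps$, and partition $K_\eps$ by assigning each point to a nearest centre. Write a point $y$ with centre $y_0$ as $y=\exp(w(y))y_0$, where $|w(y)|\ll2^{-p_0}$. As coordinates on $\fg$ we take the six entries $w_r$ together with $w_{11}$ and $w_{22}$.

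Let $\bp$ assign an integer $p_i\in[p_0,7p_0/4]$ to each coordinate $w_i$. Let $\cP_\bp$ be the refinement of our partition by the values of the eight integers $\lfloor2^{p_i}w_i(y)\rfloor$. It is adapted to the box $B(\bp)=\{w:|w_i|\le2^{-p_i}\text{ for all }i\}$. We write $\cP(y)$ for the atom containing $y$, and put
\[
\cH(\bp)=H\bigl(\cP_\bp(z)\mid s,n\bigr).
\]
The constant vector is denoted by $p$, and $(p;p'\text{ at }r)$ is the vector equal to $p'$ at $r$ and to $p$ elsewhere. Since $X$ has finite volume and $2^{-p_0}$ is much smaller than $\delta$, the partition $\cP_p$ has $O(2^{8p})$ atoms.

\begin{lemma}[Almost invariance]\label{lem:invariance}
Let $g=a^ib^{i'}$, with integers $|i|\le T$ and $|i'|\le j$. For any partition $\cP$ with $2^{O(p_0)}$ atoms,
\[
H(\cP(gz)\mid s,n)=H(\cP(z)\mid s,n)+O(1).
\]
In particular, if $B(\bp')=\Ad(g)B(\bp)$, then $\cH(\bp')=\cH(\bp)+O(1)$.
\end{lemma}

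\begin{proof}
Applying $g$ replaces $(n,t)$ by $(n+i,t+i')$. The shift of $t$ changes each conditional law by at most $j/N$ in total variation, and so changes its entropy by $O(1+jp_0/N)$. The shift of $n$ changes the average over $n$ by $O(Tp_0/M)$. The last assertion follows from (P1) and (P2).
\end{proof}

\begin{definition}
For a root $r$ put
\[
\varphi_r(p)=\cH(p;p+j\text{ at }r)-\cH(p),\qquad
\psi_r(p)=\cH(p+j)-\cH(p+j;p\text{ at }r).
\]
\end{definition}

Thus $\varphi_r(p)$ is the entropy of the next $j$ digits of $w_r$ inside an atom of $\cP_p$. The quantity $\psi_r(p)$ is the same entropy, conditioned also on the next $j$ digits of the seven other coordinates. Hence $0\le\psi_r\le\varphi_r\le j$.

\subsection{Choice of a scale}

\begin{lemma}[Entropigeonhole principle for roots]\label{lem:pigeon}
There is an integer $p\in[p_0+2j,3p_0/2]$ such that
\[
\varphi_r(p)-\psi_r(p)=O(m)\qquad\text{for all six roots }r.
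\]
\end{lemma}

\begin{proof}
We first show that, for every $p$ in this range,
\begin{equation}\label{eq:pay}
\varphi_r(p+2j)\le\psi_r(p)+O(1).
\end{equation}
We have $g_{13}(j)=a^{2j}$, $g_{12}(j)=a^jb^{j/2}$ and $g_{23}(j)=a^jb^{-j/2}$, and the other three matrices $g_r(j)$ are their inverses. So Lemma~\ref{lem:invariance} applies to $g=g_r(j)$.

The box $\Ad(g)B(p+2j)$ is $B(\bp)$, where $\bp$ equals $p$ at $r$ and lies in $[p+j,p+4j]$ elsewhere. Applying the lemma to both terms of $\varphi_r(p+2j)$, we see that up to $O(1)$ it is the entropy of the next $j$ digits of $w_r$ given $\cP_\bp(z)$, $s$ and $n$. The partition $\cP_\bp$ refines $\cP_{(p+j;\,p\text{ at }r)}$. Conditioning reduces entropy, and \eqref{eq:pay} follows.

Now sum over $p=p_0+2ji$ for $1\le i\le m$. By \eqref{eq:pay} the sum telescopes:
\[
\sum_p\sum_r\bigl(\varphi_r(p)-\psi_r(p)\bigr)
\le\sum_r\sum_p\bigl(\varphi_r(p)-\varphi_r(p+2j)\bigr)+O(m)\le6j+O(m).
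\]
The terms on the left are nonnegative, and $j=2m^2$. So one of these $m$ values of $p$ has the stated property.
\end{proof}

Fix this $p$ from now on, and write $\varphi_r,\psi_r$ for $\varphi_r(p),\psi_r(p)$.

\subsection{The contracting roots carry entropy}

\begin{lemma}\label{lem:lower}
$\psi_{21}+\psi_{32}+\psi_{31}\ge Dj/10$.
\end{lemma}

\begin{proof}
Consider the itinerary $\bigl(\cP_p(a^{-ij}z)\bigr)_{0\le i\le T/j}$. If two values of $t$ give the same itinerary, then the corresponding points are displaced by $I+O(2^{j-p})$ at all times in $[n-T,n]$, so the pair is close throughout. By Lemma~\ref{lem:separation}, the entropy of the itinerary given $(s,n)$ is at least $(1-26\eta)\log N$.

By the chain rule and Lemma~\ref{lem:invariance}, the same entropy is at most
\[
\cH(p)+\frac Tj\Bigl(H\bigl(\cP_p(a^{-j}z)\mid\cP_p(z),s,n\bigr)+O(1)\Bigr).
\]
Let $\bp$ equal $p+j$ at the roots $21,32,31$ and $p$ elsewhere. Then $B(\bp)\subset\Ad(a^j)B(p)$. By (P1) and (P2), $\cP_\bp(z)$ determines $\cP_p(a^{-j}z)$ up to $O(1)$ choices. So the conditional entropy in the display is at most
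\[
\cH(\bp)-\cH(p)+O(1)\le\varphi_{21}+\varphi_{32}+\varphi_{31}+O(1).
\]
Since $\cH(p)=O(m^3)$, $T/j=m^2$ and $\log N\ge DT/8-1$, we obtain
\[
\varphi_{21}+\varphi_{32}+\varphi_{31}\ge\tfrac18(1-26\eta)Dj-O(m).
\]
Here $\tfrac18(1-26\eta)>0.108$ and $m=o(1)Dj$. Lemma~\ref{lem:pigeon} completes the proof.
\end{proof}

\section{Shearing and the proof of the drop}\label{sec:drop}

\begin{lemma}\label{lem:upper}
For $r'\in\{21,32,31\}$ we have $\psi_{r'}\le(0.02+o(1))Dj$.
\end{lemma}

\begin{proof}
Let $r$ be $23$, $12$ or $13$ according as $r'$ is $21$, $32$ or $31$. We condition on $(s,s',n)$ and on the atom $P=\cP_p(z)$. In this proof, $H$ and $I$ without further conditioning refer to the resulting conditional law, and $\overline H,\overline I$ are their averages. Since $t$ is independent of $(s,s',n)$, the extra conditioning on $s'$ does not change the law of $z$.

\medskip\noindent\textbf{Step 1: local coordinates.}
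On $P$ write $w(z)=w_P+2^{-p}v$, where the eight coordinates of $v$ lie in $[0,1)$. Let $\hat v\in\fg$ be obtained by rounding them down to $2^{-j}\Z$. By Lemma~\ref{lem:thick}, the values of $v_r$ lie in a single leaf with parameters $(\eps/2,j)$, and so do the values of $v_{r'}$. By Lemma~\ref{lem:porous}, the first leaf is $(\rho,j)$-porous with $\rho\gg\eps^{15}$. By Lemma~\ref{lem:restrict}, applied to the second,
\begin{equation}\label{eq:cap}
H(\hat v_{r'})\le Dj+m.
\end{equation}

Put $Y=\hat v_r$. Let $W$ be the result of rounding down to $2^{-j}\Z$ the number
\[
-\sigma\hat v_{21},\qquad\sigma\hat v_{32},\qquad\text{or}\qquad
\sigma(\hat v_{33}-\hat v_{11})-\sigma^2\hat v_{31},
\]
in the three cases respectively. Then $|W|\le5$, and $W$ is a function of the coordinates of $\hat v$ other than $\hat v_r$. By \eqref{eq:shear},
\begin{equation}\label{eq:YW}
Y+W=\bigl(\Ad(u(\sigma))v\bigr)_r+O(2^{-j}).
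\end{equation}

\medskip\noindent\textbf{Step 2: $W$ is almost independent of $Y$ and of $Y+W$.}
By definition, $\overline H(Y)=\varphi_r$ and $\overline H(Y\mid W)\ge\psi_r$. We claim that also
\begin{equation}\label{eq:same}
\overline H(Y+W)=\varphi_r+O(1).
\end{equation}
Let $\bp=(p;p+j\text{ at }r)$, and fix $(s,s',n)$. By \eqref{eq:YW}, the partition defined by $(P,Y+W)$ is adapted to
\[
\bigl\{w:|w|\le2^{-p},\ |(\Ad(u(\sigma))w)_r|\le2^{-p-j}\bigr\}.
\]
This set is comparable to $\Ad(u(-\sigma))B(\bp)$, to which $u(-\sigma)\cP_\bp$ is adapted. So (P2) and \eqref{eq:zprime} give
\[
H(P,Y+W\mid s,s',n)=H(\cP_\bp(z')\mid s,s',n)+O(1)=\cH(\bp)+O(1).
\]
The last equality holds because $(s',n,t)$ has the law of $(s,n,t)$. Subtracting $H(P\mid s,s',n)=\cH(p)$ proves \eqref{eq:same}.

Now $I(W;Y)=H(Y)-H(Y\mid W)$ and $I(W;Y+W)=H(Y+W)-H(Y\mid W)$. By Lemma~\ref{lem:pigeon},
\[
\overline I(W;Y)+\overline I(W;Y+W)\le2(\varphi_r-\psi_r)+O(1)=O(m).
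\]

\medskip\noindent\textbf{Step 3: $W$ has little entropy.}
Take $L=\lceil300/D\rceil\le600/d+1$. For $C_0$ large we have $L4^L\rho^{-2}\le m^{1/2}$. Apply Lemma~\ref{lem:sum} to each conditional law and average. This gives
\[
\overline H(W)\le Dj/100+O(m^{3/2}).
\]

\medskip\noindent\textbf{Step 4: conclusion.}
Let $h$ be the entropy of $\hat v_{r'}$ given the other seven coordinates of $\hat v$, so that the average of $h$ is $\psi_{r'}$. If $|\sigma|\ge2^{-\ell}$, then $W$ and those seven coordinates determine $\hat v_{r'}$ up to $O(4^\ell)$ choices. In that case $h\le H(W)+2\ell+O(1)$. Otherwise we use $h\le Dj+m$, from \eqref{eq:cap}. By Lemma~\ref{lem:sigma},
\[
\psi_{r'}\le Dj/100+2\eta Dj+O(m^{3/2}).
\]
Finally $2\eta=1/100$ and $m^{3/2}=o(1)Dj$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drop}]
Under the standing assumptions, Lemmas~\ref{lem:lower} and~\ref{lem:upper} give $0.1\le0.06+o(1)$. This is false when $C_0$ is large.
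\end{proof}

\section{Iteration and the Diophantine application}\label{sec:iteration}

Write $\theta=0.999$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $K\ge1$ be an integer. Put $d=(1-\eta)^K$ and $\eps_i=2^{i-K}\eps$ for $0\le i\le K$, and define
\[
m_0=\bigl\lceil(2^{1/d}/\eps_0)^{C_0}\bigr\rceil,\qquad m_{i+1}=2^{m_i^4}.
\]
For $i<K$ and $M\ge m_{i+1}$, Proposition~\ref{prop:drop} gives
\[
D(\eps_{i+1},M)\le\max\{d,(1-\eta)D(\eps_i,m_i)\}.
\]
Since $D(\eps_0,m_0)\le1$, induction shows that $D(\eps,M)\le(1-\eta)^K$ for all $M\ge m_K$.

We have $m_{i+1}\le\Tow_2(m_i)$. Also $\log m_0\ll2^K+\log(1/\eps)$, so $m_0\le\Tow_{K+C_1}(1/\eps)$ for an absolute integer $C_1$. Thus $m_K\le\Tow_{3K+C_1}(1/\eps)$. For $k\ge C_1+3$, take $K=\lfloor(k-C_1)/3\rfloor$ and use $1-\eta<\theta^3$. For smaller $k$ the theorem is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume $k\ge2$. Let $f(q)=\log^{(k)}q$ when this is defined and at least $1$, and $f(q)=1$ otherwise. If $(\alpha,\beta)\in E(f)$, then $\alpha$ and $\beta$ are irrational. So, modulo $\Z^2$, the set $E(f)$ is the union over $\nu\in\{1,\frac12,\frac13,\dots\}$ of the sets
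\[
E_\nu=\{(\alpha,\beta)\in[0,1)^2:qf(q)\|q\alpha\|\|q\beta\|\ge\nu\text{ for all }q\ge1\}.
\]
It suffices to bound the upper box dimension of each $E_\nu$.

Let $n$ be large, and put $\eps_n=(\nu/f(2^n))^{1/3}\le1/2$. Define
\[
x(\alpha,\beta)=\{(q_1+q\alpha,\ q_2+q\beta,\ q):q_1,q_2,q\in\Z\},\qquad
g_n=\diag(2^{n/4},2^{n/4},2^{-n/2}).
\]
We claim that $g_nx(\alpha,\beta)\in\Omega(\eps_n,n/4)$ for $(\alpha,\beta)\in E_\nu$. Indeed, an element of $A_{n/4}g_n$ has the form $\diag(2^{t_1},2^{t_2},2^{-t_1-t_2})$ with $t_1,t_2\ge0$ and $t_1+t_2\le n$. Suppose it maps a nonzero vector of $x(\alpha,\beta)$ to one of norm less than $\eps_n$. Then $0<|q|<2^n$ and $|q|\|q\alpha\|\|q\beta\|<\eps_n^3$, contrary to the definition of $E_\nu$.

Consider a dyadic square of side $2^{-n}$ with lower left corner $(\alpha_0,\beta_0)$. Write its points as $(\alpha,\beta)=(\alpha_0,\beta_0)+2^{-n}(v_{13},v_{23})$. Then
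\[
g_nx(\alpha,\beta)=\exp\bigl(2^{-n/4}(v_{13}E_{13}+v_{23}E_{23})\bigr)\,g_nx(\alpha_0,\beta_0).
\]
Apply Lemma~\ref{lem:thick} with $p=n/4$ and $j=\lfloor n/20\rfloor$ to the roots $13$ and $23$. It shows that $E_\nu$ meets at most $\cN(\eps_n/2,j)^2$ of the dyadic subsquares of side $2^{-n-j}$.

For $n$ large, $2/\eps_n=2(\nu^{-1}\log^{(k-1)}n)^{1/3}\le\log^{(k-1)}j$. That is, $j\ge\Tow_{k-1}(2/\eps_n)$. By Theorem~\ref{thm:B}, the number of subsquares is at most $2^{C\theta^kj}$. Now iterate along the sequence $n\mapsto n+\lfloor n/20\rfloor$. Its consecutive terms have ratio at most $21/20$, so $E_\nu$ has upper box dimension $O(\theta^k)$.

Finally, $\log^*q\le\log^{(k)}q$ for large $q$. Hence $E(\log^*)\subset E(\log^{(k)})$ for every $k$, and $E(\log^*)$ has packing dimension zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The set $K_\eps$ is covered by $O(2^{8n})$ balls of radius $2^{-n}$, so we may assume that $k$ is large. Start at $p=\lceil\sqrt n\rceil$, with a cover by $O(2^{8p})$ balls of radius $2^{-p}$.

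Given $p<n$, put $j=\lfloor p/5\rfloor$ and $p'=\min\{p+j,n\}$. Then $j\ge\Tow_{k-3}(2/\eps)$. A ball of radius $2^{-p}$ is covered by $O(1)$ sets of points $\exp(w_0+2^{-p}v)y$, where $|w_0|\ll2^{-p}$ and the eight coordinates of $v$ range over $[0,1)$. On the part lying in $\Omega(\eps,n)$, Lemma~\ref{lem:thick} places each of the six root coordinates on a leaf. So this part is covered by
\[
O\bigl(4^{p'-p}\cN(\eps/2,j)^6\bigr)\le2^{2(p'-p)+O(\theta^kj+1)}
\]
balls of radius $2^{-p'}$, by Theorem~\ref{thm:B}. After $O(\log n)$ steps we reach radius $2^{-n}$ with $2^{2n+O(\theta^kn+\sqrt n)}$ balls. Since $n\ge\Tow_k(2)$, we have $\sqrt n\ll\theta^kn$.
\end{proof}

\end{document}
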